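\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\md}{mod}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inv}{Inv}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fI}{\mathfrak{I}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
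\newcommand{\Z}{\mathbb{Z}}
\newcommand{\wt}{\widetilde}
\newcommand{\ot}{\otimes}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Regular subalgebras of injective factors]{Classification of regular subalgebras of injective factors with arbitrary relative commutant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the regular subalgebras with expectation $B\subset M$ of injective factors of any type, with no condition on the relative commutant. Such an inclusion gives a discrete measured groupoid $\cG$, which acts on $B$ and on $B'\cap M$ with opposite $3$-cocycles. The modular invariants of these two actions determine the inclusion if and only if $\cG$ is amenable or $B$ is of type I. In all cases, the inclusion is determined by the outer action on $B$ together with the modular invariant of the action on $B'\cap M$. We find the range of the invariant by constructing model actions, and we compute from it the flow of weights of $M$. Finally, we show that the classification fails without the expectation, even for irreducible subfactors with a countable abelian Weyl group.
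\end{abstract}

\maketitle

\section{Introduction}

All von Neumann algebras have separable predual. A subalgebra is \emph{with expectation} if it is the range of a faithful normal conditional expectation. We write $R$ and $R_\infty$ for the injective factors of type $\mathrm{II}_1$ and $\mathrm{III}_1$. The rest of the terminology is explained in Section \ref{sec:prelim}.

\textit{Earlier work on regular subalgebras:} The Cartan subalgebras of an injective factor are all conjugate \cite{CFW}, and the irreducible regular subfactors of $R$ are classified by their Weyl groups \cite{Oc}. Popa, Shlyakhtenko and Vaes \cite{PSV} joined these results: a regular $B\subset R$ with $B'\cap R=\cZ(B)$ is determined by its type and an amenable groupoid. Chakraborty \cite[Theorem A]{Ch} treated arbitrary injective factors $M$. He considers regular subalgebras with expectation such that $B'\cap M=\cZ(B)$ and $\wt B'\cap\wt M=\cZ(\wt B)$, and proves that the type, the groupoid and the Connes--Takesaki module form a complete invariant.

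The condition on the cores can be removed with Masuda's classification of groupoid actions \cite{Ma22}. The condition $B'\cap M=\cZ(B)$ is of a different nature, since without it $M$ is not a crossed product of $B$ by a free action. For regular subfactors of type $\mathrm{II}_1$, it is known that $M$ is a cocycle crossed product of $B\vee(B'\cap M)$ \cite{Cho,Cam}. Bakshi, Gupta, Guruprasad and Pal \cite{BGGP} recently described the regular diagonal subfactors, and observed that Connes' obstruction separates some which have the same Weyl group. In this paper we remove both relative commutant conditions, in all types.

\textit{Earlier work on actions:} Actions of discrete amenable groups on injective factors are classified by modular invariants; see \cite{Co75,Oc,ST85,KwST,KaST} and the unified proof in \cite{Ma13}. Actions with a nontrivial $3$-cocycle were classified by Katayama and Takesaki \cite{KT} for groups and by Masuda \cite{Ma22} for groupoids. The invariants of a single action that we use are theirs.

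\textit{The invariant:} Let $B=\int_X^\oplus B_x$ be the central decomposition of a regular subalgebra with expectation $B\subset M$, and put $C=B'\cap M$. A unitary in $\cN_M(B)$ induces isomorphisms $B_x\to B_{x'}$. We call their classes modulo inner automorphisms \emph{germs}. The germs form a discrete measured groupoid $\cG=\cG_{B\subset M}$. This groupoid acts on $B$ with a scalar obstruction $\omega\in Z^3(\cG,\T)$, and on $C$ with obstruction $\bar\omega$. In particular it acts on the space $Y$ given by $\cZ(C)=L^\infty(Y)$, and $\cG\ltimes Y$ acts on the central decomposition of $C$. The actions of $\cG$ on $B$ and of $\cG\ltimes Y$ on $C$ have \emph{modular data} $\fa$ and $\fb$, each consisting of a type, an action on a field of flows, and a characteristic cocycle. We put
\[
\Inv(B\subset M)=(\cG,\omega,Y,\fa,\fb).
\]
Under the hypotheses of \cite{Ch}, this reduces to the invariant used there (Remark \ref{rem:special}).

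\textit{First main theorem and outline of the proof:} Injectivity of $M$ forces $\cG\ltimes Y$ to be amenable, but it does not force $\cG$ to be amenable. This decides whether the invariant is complete.

\begin{maintheorem}\label{thm:A}
Let $B$ be a regular subalgebra with expectation of an injective factor $M$. The following are equivalent.
\begin{enumerate}[(i)]
\item Every regular subalgebra with expectation $B_1\subset M$ with $\Inv(B_1\subset M)\cong\Inv(B\subset M)$ is conjugate to $B$ by an automorphism of $M$.
\item The groupoid $\cG_{B\subset M}$ is amenable, or $B$ is of type $\mathrm{I}$.
\end{enumerate}
Condition (ii) holds whenever $\cZ(B'\cap M)$ equals $\cZ(B)$ or is finite dimensional, and whenever $M$ is finite.
\end{maintheorem}

In Section \ref{sec:structure} we write $M$ as the crossed product of $B\vee C$ by the tensor product of the two actions. This reduces (ii)$\Rightarrow$(i) to a uniqueness theorem for actions with a $3$-cocycle, which are not necessarily free. That theorem is stated for free actions in \cite{Ma22}. We prove the version we need in Section \ref{sec:actions}, following Masuda's strategy. For (i)$\Rightarrow$(ii) we adapt Jones' idea \cite{Jo83} of distinguishing a Bernoulli shift from its tensor product with the trivial action by means of central sequences.

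\textit{Second main theorem:} When $\cG$ is not amenable, the only information missing from the invariant is the outer action on $B$ itself. The next theorem holds for every $\cG$.

\begin{maintheorem}\label{thm:B}
Let $(\alpha,u)$ be a free $\omega$-action of a discrete measured groupoid $\cG$ on a field of injective factors $(B_x)_{x\in X}$, and let $B=\int_X^\oplus B_x$. Consider the injective factors $M\supset B$ in which $B$ is regular with expectation and whose germs are the classes of the $\alpha_g$. Up to isomorphisms that are the identity on $B$, they are in bijection with the isomorphism classes of pairs $(Y,\fb)$, where $p\colon Y\to X$ is an ergodic amenable $\cG$-space and $\fb$ is a $p^*\bar\omega$-datum on $\cG\ltimes Y$.
\end{maintheorem}

Thus two arbitrary inclusions are isomorphic if and only if some isomorphism $B_1\to B_2$ matches their germs and their pairs $(Y,\fb)$. The outer action cannot be replaced by less: every countable subgroup of $\Out(R)$ occurs for a regular subfactor with expectation of $R_\infty$ (Remark \ref{rem:universal}).

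\textit{Model actions and third main theorem:} In Section \ref{sec:models} we construct Bernoulli type actions with prescribed modular data. They give the range of the invariant.

\begin{maintheorem}\label{thm:C}
A tuple $\fI=(\cG,\omega,Y,\fa,\fb)$ is the invariant of a regular subalgebra with expectation of some injective factor $M$ if and only if
\begin{enumerate}[(a)]
\item $\cG\ltimes Y$ is ergodic and amenable,
\item $\fa$ is free, and
\item $\omega$ is a coboundary in case $\fa$ is of type $\mathrm{I}$.
\end{enumerate}
The factor $M$ is determined by $\fI$, and its flow of weights is the flow $F(\fI)$ of Definition \ref{def:flow}.
\end{maintheorem}

For a given injective type III factor $M$, the conjugacy classes of regular subalgebras with expectation and amenable groupoid therefore correspond bijectively to the classes of such tuples with $\cG$ amenable and $F(\fI)$ isomorphic to the flow of weights of $M$.

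\textit{The role of the expectation:} The only remaining hypothesis on the regular subalgebra is the expectation. It cannot be omitted, either here or in \cite[Theorem A]{Ch}.

\begin{maintheorem}\label{thm:D}
There are pairwise nonconjugate irreducible regular subfactors $B_\varepsilon\subset R_\infty$, $\varepsilon\in[0,1)$, all isomorphic to $R_\infty$, which have the same Weyl group $\bigoplus_{\mathbb N}\Z/2\Z$ acting on them by the same centrally free action. Only $B_0$ is with expectation.
\end{maintheorem}

We do not attempt to classify regular subalgebras without expectation.

\section{Preliminaries}\label{sec:prelim}

\subsection{Cores and flows of weights}
Let $(\wt P,\theta,\tau)$ be the continuous core of a von Neumann algebra $P$. It is generated by $P$ and unitaries $\varphi^{is}$, with $\theta_r(\varphi^{is})=e^{-irs}\varphi^{is}$, $\tau\theta_r=e^{-r}\tau$ and $\wt P^\theta=P$. An isomorphism $\phi$ has a canonical extension, given by $\wt\phi(\varphi^{is})=(\varphi\phi^{-1})^{is}$. It preserves $\tau$, commutes with $\theta$, and depends continuously on $\phi$ in the $u$-topology. Its restriction to the center is $\md(\phi)$.

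A \emph{marked flow} consists of a symbol $\mathrm{I}_n$ ($1\le n\le\infty$), $\mathrm{II}_1$, $\mathrm{II}_\infty$ or $\mathrm{III}$, called its type, and an ergodic flow $\theta$ on an abelian von Neumann algebra $F$. The flow is isomorphic to the translation flow on $L^\infty(\R)$ exactly when the type is not III. Isomorphisms must preserve the type and the flow. In types I and $\mathrm{II}_1$, we require that $F=L^\infty(\R)$ and allow only the identity as an isomorphism. A factor $P$ has a marked flow $\cZ(\wt P)$, identified with $L^\infty(\R)$ in types I and $\mathrm{II}_1$ by means of the canonical trace. We use the following facts.

\begin{enumerate}[(F1)]
\item If $\theta$ is a flow on a semifinite algebra $(\cT,\tau)$ with $\tau\theta_r=e^{-r}\tau$, then $(\cT,\theta,\tau)$ is canonically the core of $\cT^\theta$. Trace preserving isomorphisms commuting with $\theta$ are the canonical extensions of their restrictions \cite[Chapter XII]{Ta}.
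\item We have $P'\cap\wt P=\cZ(\wt P)$ \cite{CT}. If $P$ is a factor, $\phi\in\Aut(P)$, and some nonzero $a\in\wt P$ satisfies $ab=\phi(b)a$ for all $b\in P$, then $\wt\phi$ is inner. (Patching $\theta$-translates of the polar part of $a$, as in the proof of \cite[Lemma 3.2]{Ch}, makes $a$ unitary; then see \cite[Section 2]{Ma13}.)
\item Every isomorphism between the marked flows of two injective factors is the module of an isomorphism of the factors \cite{Co76,Kr,Ha,ST98}. An automorphism $\phi$ of an injective factor is approximately inner if and only if $\md(\phi)=\id$. It is centrally trivial if and only if $\wt\phi$ is inner \cite{Co75,Co76,KwST}.
\item Let $P$ be a factor, $\fu$ a free ultrafilter, and $P_\fu\subset P^\fu$ the asymptotic centralizer and the ultrapower. Suppose that a countable amenable group acts on $P_\fu$, and that each nontrivial element is induced by a centrally nontrivial automorphism of $P$. Then every $1$-cocycle in $\cU(P_\fu)$ is a coboundary \cite[Lemma 5.7, Proposition 7.2]{Oc}.
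\end{enumerate}

\subsection{Groupoids}
We follow \cite[Section 2]{PSV} for discrete measured groupoids and measurable fields. In particular, null sets are discarded without comment, and objects that exist in almost every fiber are chosen measurably by von Neumann's selection theorem.

For a groupoid $\cG$ with unit space $X$, we write $\cG^x=t^{-1}(x)$, $\Gamma_x$ for the isotropy groups, and $\cR$ for the orbit equivalence relation. A \emph{bisection} is a Borel set on which $s$ and $t$ are injective. It is \emph{full} if both are onto. Countably many full bisections cover $\cG$.

The groupoid is amenable if there is a conditional expectation $L^\infty(\cG)\to L^\infty(X)$, not necessarily normal, that is equivariant for left translation by full bisections. Here $L^\infty(X)$ is embedded using $t$. Equivalently, $\cR$ and almost all $\Gamma_x$ are amenable \cite{AR}. In that case $\cR$ is generated by one transformation \cite{CFW}. Removing a point of each finite orbit from its domain gives a partial transformation $T$ whose graph is a treeing of $\cR$. We then fix arrows $g_x\in\cG$ from $x$ to $Tx$. Every element of $\cG$ is uniquely the product of a reduced word in the $g_x^{\pm1}$ and an isotropy element.

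\begin{theorem}[{\cite[Theorem 3.5]{PSV}}]\label{thm:PSV}
Let $\cR$ be an amenable equivalence relation on $X$. Let $(G_x\curvearrowright\cP_x)_{x\in X}$ be a measurable field of continuous actions of Polish groups on nonempty Polish spaces, with all orbits dense. Suppose that $\cR$ acts on this field by conjugacies, with underlying homeomorphisms $\gamma_{(x,y)}\colon\cP_y\to\cP_x$. Then there are measurable $\pi_x\in\cP_x$ and $b(x,y)\in G_x$ such that $\pi_x=b(x,y)\cdot\gamma_{(x,y)}(\pi_y)$ for $(x,y)\in\cR$.
\end{theorem}

A \emph{$\cG$-space} is a standard probability space $Y$ with a nonsingular factor map $p\colon Y\to X$ and a nonsingular action of $\cG$ on the fibers. We call it ergodic or amenable if $\cG\ltimes Y$ is. The morphism $\cG\ltimes Y\to\cG$ is also denoted by $p$.

\subsection{Actions with a $3$-cocycle}
All cochains are measurable and normalized, that is, equal to $1$ when an argument is a unit. Let $\omega\in Z^3(\cG,\T)$. An \emph{$\omega$-action} on a field of von Neumann algebras $(P_x)$ consists of isomorphisms $\alpha_g\colon P_{s(g)}\to P_{t(g)}$, trivial on units, and a cochain $u(g,h)\in\cU(P_{t(g)})$, such that
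\begin{equation}\label{eq:action}
\begin{gathered}
\alpha_g\alpha_h=\Ad u(g,h)\circ\alpha_{gh},\\
\alpha_g(u(h,k))\,u(g,hk)=\omega(g,h,k)\,u(g,h)\,u(gh,k).
\end{gathered}
\end{equation}
An action on factors is \emph{free} if $\alpha_g$ is outer for all nontrivial $g\in\Gamma_x$. A \emph{cocycle conjugacy} from $(\alpha^1,u^1)$ to $(\alpha^2,u^2)$ consists of isomorphisms $\phi_x\colon P^1_x\to P^2_x$ and a cochain $w_g\in\cU(P^2_{t(g)})$ with
\begin{equation}\label{eq:conj}
\begin{gathered}
\phi_{t(g)}\alpha^1_g\phi_{s(g)}^{-1}=\Ad w_g\circ\alpha^2_g,\\
\phi_{t(g)}(u^1(g,h))=w_g\,\alpha^2_g(w_h)\,u^2(g,h)\,w_{gh}^*.
\end{gathered}
\end{equation}
Cocycle conjugacies compose by $(\phi',w')(\phi,w)=(\phi'\phi,\phi'(w)w')$. If $\phi=\id$, we speak of a \emph{perturbation}. For a scalar $2$-cochain $\kappa$, the \emph{twist} $(\alpha,\kappa u)$ is an $\omega\,\partial\kappa$-action, where
\[
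\partial\kappa(g,h,k)=\kappa(h,k)\,\kappa(g,hk)\,\bar\kappa(g,h)\,\bar\kappa(gh,k).
\]

When $\omega=1$, we have a cocycle action and can form the crossed product of $P=\int^\oplus P_x$. It is generated by $P$ and partial isometries $\ell(\cV)$, indexed by the bisections, that implement $\alpha$ and multiply according to $u$. It is characterized by these relations and a faithful normal expectation $E_P$ with $E_P(\ell(\cV))=1_{\cV\cap X}$. An element $a$ is determined by its Fourier coefficients $a(g)=E_P(a\ell(\cV)^*)_{t(g)}$, where $g\in\cV$.

For $n\in\Gamma_{s(g)}$, put ${}^gn=gng^{-1}$ and $d(g,n)=u(g,n)u({}^gn,g)^*$. Then $\alpha_g\alpha_n\alpha_g^{-1}=\Ad d(g,n)\circ\alpha_{{}^gn}$. Define
\begin{align*}
\omega_{\mathrm I}(g;m,n)&=\omega(g,m,n)\,\bar\omega({}^gm,g,n)\,\omega({}^gm,{}^gn,g),\\
\omega_{\mathrm{II}}(g,h;n)&=\omega(g,h,n)\,\bar\omega(g,{}^hn,h)\,\omega({}^{gh}n,g,h).
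\end{align*}
Applying \eqref{eq:action} at the three triples that occur in each of these scalars gives
\begin{gather}
\alpha_g(u(m,n))\,d(g,mn)=\omega_{\mathrm I}(g;m,n)\,d(g,m)\,\alpha_{{}^gm}(d(g,n))\,u({}^gm,{}^gn),\label{eq:d1}\\
\alpha_g(d(h,n))\,d(g,{}^hn)\,\alpha_{{}^{gh}n}(u(g,h))=\omega_{\mathrm{II}}(g,h;n)\,u(g,h)\,d(gh,n).\label{eq:d2}
\end{gather}

\subsection{Modular data}
The following definition repackages \cite[Section 2]{Ma22}. For $g\in\cG\times\R$, the expressions ${}^gn$, $\omega$, $u$ and $d$ are evaluated at the first coordinate of $g$.

\begin{definition}\label{def:datum}
An \emph{$\omega$-datum} $\fa=(F,\Lambda,\mu,\lambda)$ on $\cG$ consists of the following.
\begin{itemize}
\item A field of marked flows $(F_x)$ on which $\cG$ acts by isomorphisms. We write $g\cdot z$ for the resulting action of $\cG\times\R$.
\item A conjugation invariant field of subgroups $\Lambda_x\subset\Gamma_x$ acting trivially on $F_x$, with $\Lambda_x=\Gamma_x$ in type I.
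\item Cochains $\mu(m,n)\in\cU(F_x)$ for $m,n\in\Lambda_x$, and $\lambda(g,n)\in\cU(F_{t(g)})$ for $g\in\cG\times\R$ and $n\in\Lambda_{s(g)}$, the latter continuous in the real variable, such that
\end{itemize}
\begin{align}
\mu(l,m)\mu(lm,n)&=\omega(l,m,n)\,\mu(m,n)\mu(l,mn),\label{eq:c1}\\
\lambda(g,m)\lambda(g,n)\mu({}^gm,{}^gn)&=\omega_{\mathrm I}(g;m,n)\,(g\cdot\mu(m,n))\,\lambda(g,mn),\label{eq:c2}\\
\lambda(gh,n)&=\omega_{\mathrm{II}}(g,h;n)\,(g\cdot\lambda(h,n))\,\lambda(g,{}^hn),\label{eq:c3}\\
\lambda(m,n)\mu({}^mn,m)&=\mu(m,n).\label{eq:c4}
\end{align}
A cochain $z_n\in\cU(F_x)$ gives an \emph{equivalent} datum, in which $\mu(m,n)$ is multiplied by $z_mz_nz_{mn}^*$ and $\lambda(g,n)$ by $(g\cdot z_n)z_{{}^gn}^*$. An \emph{isomorphism} between two data with the same $\Lambda$ is an equivariant field of isomorphisms of marked flows that carries the first datum to one equivalent to the second.

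The \emph{twist} $\fa^\kappa$ is the $\omega\,\partial\kappa$-datum obtained by multiplying $\mu$ by $\bar\kappa$ and $\lambda(g,n)$ by $\bar\kappa(g,n)\kappa({}^gn,g)$. The datum is \emph{free} if the homomorphisms
\[
\Lambda_x\to H^1(\R,\cU(F_x)),\qquad n\mapsto[\,r\mapsto\lambda((x,r),n)\,]
\]
are injective. In that case the groups $\Lambda_x$ are abelian.
\end{definition}

Let $(\alpha,u)$ be an $\omega$-action on factors $P_x$. Put $F_x=\cZ(\wt P_x)$, $\wt\alpha_{(g,r)}=\wt\alpha_g\theta_r$ and $\Lambda_x=\{n\in\Gamma_x:\wt\alpha_n\text{ is inner}\}$. A \emph{frame} is a cochain $V_n\in\cU(\wt P_x)$, $n\in\Lambda_x$, with $\Ad V_n=\wt\alpha_n$. It defines $\mu$ and $\lambda$ by
\begin{equation}\label{eq:frame}
V_mV_n=\mu(m,n)u(m,n)V_{mn},\qquad\wt\alpha_g(V_n)=\lambda(g,n)d(g,n)V_{{}^gn}.
\end{equation}
In view of \eqref{eq:action}, \eqref{eq:d1} and \eqref{eq:d2}, the identities \eqref{eq:c1}--\eqref{eq:c4} express respectively that the product $V_lV_mV_n$ is associative, that $\wt\alpha_g(V_m)\wt\alpha_g(V_n)=\wt\alpha_g(V_mV_n)$, that $\wt\alpha_g\wt\alpha_h(V_n)=\Ad u(g,h)\,\wt\alpha_{gh}(V_n)$, and that $\wt\alpha_m(V_n)V_m=V_mV_n$. So the action has an $\omega$-datum.

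Changing the frame gives all the equivalent data, and twisting the action twists the datum. A cocycle conjugacy $(\phi,w)$ carries a frame $V_n$ to the frame $w_n^*\wt\phi(V_n)$, whose $\mu$ and $\lambda$ are the images of the old ones under $\md(\phi)$. Finally, $\alpha_n$ is inner exactly when $V_n$ can be chosen $\theta$-invariant. Hence the action is free if and only if its datum is free.

By (F3), the classification theorem for groups can be stated as follows. No freeness is assumed.

\begin{theorem}[{\cite[Theorem 2.3]{Ma13}}]\label{thm:Masuda}
Consider two cocycle actions of a countable amenable group on injective factors. Every isomorphism $f$ between their data is the module of a cocycle conjugacy.
\end{theorem}

\section{Regular inclusions and pairs of actions}\label{sec:structure}

A \emph{system} consists of a groupoid $\cG$, a cocycle $\omega\in Z^3(\cG,\T)$, a free $\omega$-action $(\alpha,u)$ on a field of factors $(B_x)$, and an $\bar\omega$-action $(\beta,v)$ on a field of nonzero von Neumann algebras $(C_x)$. Then $(\alpha\ot\beta,u\ot v)$ is a cocycle action. We put
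\[
B=\int^\oplus B_x,\quad C=\int^\oplus C_x,\quad N=\int^\oplus B_x\ot C_x,\quad M=N\rtimes\cG.
\]
\emph{Twisting} the system by $\kappa$ means replacing $u$ and $v$ by $\kappa u$ and $\bar\kappa v$. This does not change $B\subset M$.

\begin{proposition}\label{prop:structure}
\begin{enumerate}[(1)]
\item For every system, $B\subset M$ is regular with expectation and $B'\cap M=C$. The group $\cN_M(B)$ is the union of the sets $\cU(B)\cU(C)\ell(\cV)$ over all full bisections $\cV$. In particular, $\cG$ is the groupoid of germs.
\item Every regular inclusion with expectation comes from a system.
\item Two systems give isomorphic inclusions if and only if, after identifying the groupoids by an isomorphism and twisting the first system, the two actions $\alpha^i$ are cocycle conjugate and so are the two actions $\beta^i$.
\item Two systems with the same $(\cG,\omega,\alpha,u)$ give inclusions that are isomorphic through the identity on $B$ if and only if the actions $\beta^i$ are cocycle conjugate.
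\end{enumerate}
\end{proposition}

\begin{proof}
Slicing the second tensor factor shows the following.
\begin{itemize}
\item[$(*)$] If $\phi_1,\phi_2\colon B_x\to B_{x'}$ are isomorphisms and a nonzero $a\in B_{x'}\ot C_{x'}$ satisfies $a\phi_1(b)=\phi_2(b)a$ for all $b$, then $\phi_2\phi_1^{-1}$ is inner.
\end{itemize}

(1) Regularity is clear. Composing $E_N$ with slices by faithful normal states on the $C_x$ gives an expectation onto $B$. Let $w\in\cN_M(B)$. Then $\Ad w|_B$ is given by a transformation $S$ of $X$ and isomorphisms $\phi_x\colon B_x\to B_{Sx}$. The Fourier coefficients of $w$ satisfy
\[
w(g)\alpha_g(b_{s(g)})=(wbw^*)_{t(g)}\,w(g)\qquad(b\in B).
\]
If $w(g)\ne0$, central elements $b$ show that $Ss(g)=t(g)$. Then $(*)$ shows that $\alpha_g$ and $\phi_{s(g)}$ agree modulo inner automorphisms. By freeness, each $\cG^x$ contains at most one such $g$. It contains at least one because $ww^*=1$. So the support of $w$ is a full bisection $\cV$. The unitary $w\ell(\cV)^*\in N$ induces an inner automorphism of $B$, so it belongs to $\cU(B)\cU(C)$. The same argument with $\Ad w|_B=\id$ gives $B'\cap M=B'\cap N=C$.

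(2) Let $E\colon M\to B$ be the expectation. Put $C=B'\cap M$ and $N=B\vee C$, and disintegrate $B$ and $C$ over $\cZ(B)=L^\infty(X)$. Since $E(C)=\cZ(B)$, we have $E(c)(x)=\psi_x(c_x)$ for faithful normal states $\psi_x$ on $C_x$. If $\varphi=\int\varphi_x$ is a faithful normal state on $B$, then $\varphi E(bc)=\int\varphi_x(b_x)\psi_x(c_x)$. Comparing GNS representations gives $N=\int^\oplus B_x\ot C_x$. The modular group of $\varphi E$ preserves $B$, hence also $C$ and $N$. By Takesaki's theorem, there is a faithful normal expectation $E_N$ onto $N$.

Choose a countable group $G_0\subset\cN_M(B)$ that generates $M$. It acts on $X$, and the groupoid $G_0\ltimes X$ acts on the fields $(B_x)$ and $(C_x)$. For $a\in G_0$, let $X_a$ be the measurable set of points $x$ such that $ax=x$ and $(a,x)$ acts on $B_x$ by an inner automorphism. Then
\[
a1_{X_a}=b_ac_a\quad\text{with }b_a\in\cU(B1_{X_a}),\ c_a\in\cU(C1_{X_a}),
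\]
and we take $b_1=c_1=1$. We have $E_N(a)b=(aba^*)E_N(a)$ for $b\in B$. By $(*)$, $E_N(a)$ is supported on $X_a$. Therefore $E_N(a)=a1_{X_a}$.

Let $\cG$ be the quotient of $G_0\ltimes X$ by the normal subgroupoid $\{(a,x):x\in X_a\}$. Enumerate $G_0$ starting with $1$, and represent $g\in\cG$ by $(a(g),s(g))$ with $a(g)$ as early as possible. This makes $\cG$ a discrete measured groupoid. Let $\alpha_g$ and $\beta_g$ be the actions of this representative. For composable $g,h$, put $k=a(g)a(h)a(gh)^{-1}$. Then $t(g)\in X_k$, and we set $u(g,h)=(b_k)_{t(g)}$ and $v(g,h)=(c_k)_{t(g)}$.

The partial isometries
\[
\ell(\cV)=\sum_{a\in G_0}a\,1_{\{s(g)\,:\,g\in\cV,\ a(g)=a\}}
\]
implement $\alpha\ot\beta$, multiply according to $u\ot v$, and satisfy $E_N(\ell(\cV))=1_{\cV\cap X}$. Every $a\in G_0$ belongs to some $\cU(N)\ell(\cV)$. Hence $M=N\rtimes\cG$. The action $\alpha$ is free by construction. As the $B_x$ are factors, \eqref{eq:action} holds for $(\alpha,u)$ with a scalar $3$-cocycle $\omega$. Since $u\ot v$ is a $2$-cocycle, it holds for $(\beta,v)$ with $\bar\omega$.

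(3), (4) The tensor product of two cocycle conjugacies is a cocycle conjugacy, and gives an isomorphism of inclusions. Conversely, an isomorphism $\Theta$ of inclusions restricts to fields of isomorphisms $\phi_x$ on $B$ and $\psi_x$ on $C$. It identifies the groupoids of germs. By (1), $\Theta(\ell(\cV))\in\cU(B_2)\cU(C_2)\ell(\cV)$ for every full bisection $\cV$. Partition $\cG$ into countably many subsets of full bisections, one of which is $X$. We get cochains $w_g$ and $w'_g$ such that $(\phi\ot\psi,w\ot w')$ is a cocycle conjugacy between the tensor product actions. The first line of \eqref{eq:conj} then holds in each tensor factor. The second line holds up to mutually inverse scalars, which are removed by a twist. If $\phi=\id$, then $w_g$ is scalar and can be absorbed into $w'_g$, so no twist is needed.
\end{proof}

Given a system, write $\cZ(C)=L^\infty(Y)$. The restriction of $\beta$ to the centers is a genuine action, so $Y$ is a $\cG$-space. Put $\cH=\cG\ltimes Y$. Disintegrating over $Y$, we regard $(\beta,v)$ as a $p^*\bar\omega$-action of $\cH$ on a field of factors $(C_y)_{y\in Y}$. A cocycle conjugacy between two actions $\beta^i$ of $\cG$ is the same as an isomorphism of $\cG$-spaces over $X$ together with a cocycle conjugacy of the actions of $\cH$. Moreover,
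\begin{equation}\label{eq:MH}
M=\Big(\int_Y^\oplus B_{p(y)}\ot C_y\Big)\rtimes\cH .
\end{equation}
This action of $\cH$ is free because $\alpha$ is. So $N'\cap M=L^\infty(Y)$, and $M$ is a factor if and only if $\cH$ is ergodic.

\begin{definition}
We put $\Inv(B\subset M)=(\cG,\omega,Y,\fa,\fb)$, where $\fa$ is the datum of $\alpha$ on $\cG$ and $\fb$ is the datum of $\beta$ on $\cH$. Two such tuples are \emph{isomorphic} if, after identifying the groupoids by an isomorphism and then the $\cG$-spaces by an isomorphism over $X$, there is a scalar $2$-cochain $\kappa$ on $\cG$ with
\[
\omega_2=\omega_1\partial\kappa,\qquad\fa_2\cong\fa_1^{\kappa},\qquad\fb_2\cong\fb_1^{p^*\bar\kappa}.
\]
\end{definition}

By Proposition \ref{prop:structure}(3), the isomorphism class of this tuple depends only on the isomorphism class of the inclusion.

\begin{remark}\label{rem:special}
If $B'\cap M=\cZ(B)$, then $Y=X$ and $C_x=\C$. After a twist, $v=1$ and $\omega=1$, so $\fb$ carries no information. If also $\wt B'\cap\wt M=\cZ(\wt B)$, then $\Lambda$ is trivial (see \cite[Lemma 3.2]{Ch}), and $\fa$ is just the type and the module. So Theorem \ref{thm:A} contains \cite[Theorem A]{Ch}.
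\end{remark}

\begin{lemma}\label{lem:amenable}
The algebra $M$ is injective if and only if $B$ and $C$ are injective and $\cH$ is amenable. In that case, $\cG$ is amenable as soon as there is an $\cN_M(B)$-equivariant conditional expectation $\cZ(C)\to\cZ(B)$.
\end{lemma}

\begin{proof}
Suppose that $M$ is injective. Then so are $N$, $B$ and $C$. By \eqref{eq:MH}, $L^\infty(\cH)$ acts on $L^2(M)$ by multiplying Fourier coefficients. It commutes with $N$, and the unitaries $\ell(\cV)$ act on it by left translation. A conditional expectation $\mathcal B(L^2(M))\to M$ therefore maps it equivariantly onto $N'\cap M=L^\infty(Y)$. So $\cH$ is amenable.

Conversely, if $N$ is injective and $\cH$ is amenable, the crossed product of $N$ by the isotropy bundle of $\cH$ is injective. By \cite{CFW}, $M$ is generated by this algebra and one unitary that normalizes it. So $M$ is injective \cite[Section 6]{Co76}.

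For the last claim, compose the equivariant maps $L^\infty(\cG)\to L^\infty(\cH)\to L^\infty(Y)\to L^\infty(X)$.
\end{proof}

Such an equivariant expectation exists in the three cases listed in Theorem \ref{thm:A}. Take respectively the identity, the expectation given by the uniform measure on $Y$, and the trace preserving expectation.

\section{Actions on fields of injective factors}\label{sec:actions}

\begin{theorem}\label{thm:unique}
Let $\cG$ be amenable, and let $(\alpha^i,u^i)$, $i=1,2$, be $\omega$-actions on fields of injective factors $(P^i_x)$. Every isomorphism $f$ between their data is the module of a cocycle conjugacy.
\end{theorem}

The plan of the proof, the use of conjugacies that respect frames, and Lemma \ref{lem:dense} are due to Masuda \cite{Ma22}, building on \cite{JT,ST85}. We give the details because the action on $B'\cap M$ need not be free. We begin with a groupoid form of the resolution groups of \cite{Jo79,KT}, which does not require amenability.

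\begin{lemma}\label{lem:resolution}
For every $\cG$ and $\omega$, there are a discrete measured groupoid $\cK$ over $X$, a surjective morphism $\pi\colon\cK\to\cG$ whose kernel is a field of countable abelian groups $A_x$, and a scalar cochain $\zeta$ on $\cK$ with $\partial\zeta=\pi^*\omega$.
\end{lemma}

\begin{proof}
Let $\cG$ act on the groups $\T^{\cG^x}$ by $(g\xi)(k)=\xi(g^{-1}k)$. Define $c(g,h)\in\T^{\cG^{t(g)}}$ by $c(g,h)(k)=\omega(k^{-1},g,h)$. The cocycle identity for $\omega$ says that
\begin{equation}\label{eq:res}
(g\,c(h,l))\,c(g,hl)=\omega(g,h,l)\,c(g,h)\,c(gh,l).
\end{equation}
So the image $\dot c$ of $c$ modulo constant functions is a $2$-cocycle. Let $A_x\subset\T^{\cG^x}/\T$ be the countable group generated by the translates of its values. Let $\cK$ consist of the pairs $(a,g)$ with $a\in A_{t(g)}$, with the product
\[
(a,g)(a',h)=(a\,(ga')\,\dot c(g,h),gh).
\]
For $a\in A_x$, let $\hat a$ be its representative with $\hat a(x)=1$. Put $\zeta((a,g),(a',h))=\hat a'(g^{-1})$. At the triple $(a,g),(a',h),(a'',l)$, the four values of $\zeta$ that occur in $\partial\zeta$ are, in order,
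\[
\hat a''(h^{-1}),\quad\hat a'(g^{-1})\,\hat a''((gh)^{-1})\,\overline{\hat a''(h^{-1})}\,\omega(g,h,l),\quad\hat a'(g^{-1}),\quad\hat a''((gh)^{-1}).
\]
Hence $\partial\zeta=\pi^*\omega$.
\end{proof}

In the setting of Theorem \ref{thm:unique}, choose frames $V^i$ for which $f$ carries $(\mu^1,\lambda^1)$ exactly to $(\mu^2,\lambda^2)$. Let $\cP_x$ be the set of cocycle conjugacies $(\phi,w)$ between the restrictions of the two actions to $\Gamma_x$ such that
\begin{equation}\label{eq:framed}
\md(\phi)=f_x,\qquad\wt\phi(V^1_n)=w_nV^2_n\quad(n\in\Lambda_x).
\end{equation}
It is a Polish space for the $u$-topology on $\phi$ and pointwise strong convergence of $w$. The group $\cU(P^2_x)$ acts on it continuously by
\[
b\cdot(\phi,w)=(\Ad b\circ\phi,\ (bw_g\alpha^2_g(b^*))_g).
\]
We omit the index $x$ in the proofs of the next two lemmas.

\begin{lemma}\label{lem:nonempty}
The space $\cP_x$ is nonempty.
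\end{lemma}

\begin{proof}
In type I we have $\Lambda=\Gamma$. Take any isomorphism $\phi$ and put $w_n=\wt\phi(V^1_n)V_n^{2*}$. By \eqref{eq:frame}, $w_n$ is $\theta$-invariant and \eqref{eq:conj} holds.

Suppose that the type is not I. Apply Lemma \ref{lem:resolution} to $\Gamma$, obtaining $\pi\colon K\to\Gamma$ and $\zeta$. The group $K$ is amenable. Pull back both actions and their frames to $K$, and twist by $\bar\zeta$. We get cocycle actions of $K$ whose data are matched by $f$, with normal subgroup $L=\pi^{-1}(\Lambda)$. By Theorem \ref{thm:Masuda}, there is a cocycle conjugacy $(\phi,w)$ between them with module $f$.

Define its \emph{defect} $z_n\in\cU(F^2)$ by $\wt\phi(V^1_n)=z_nw_nV^2_n$, for $n\in L$. The frames $z_nV^2_n$ and $V^2_n$ have the same $\mu$ and $\lambda$. So $z$ is multiplicative, and $g\cdot z_n=z_{{}^gn}$ for $g\in K\times\R$. Since the flow is ergodic, $z$ is a $K$-invariant scalar character of $L$. Defects multiply under composition.

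We remove $z$ with a model action, in the spirit of \cite{JT,ST85}. The crossed product $R_1=(\bigotimes_KR)\rtimes L$ by the shift is an injective $\mathrm{II}_1$ factor. Denote its canonical unitaries by $e_n$. The shift extends to an action $\rho$ of $K$ on $R_1$ with $\rho_k(e_n)=e_{knk^{-1}}$, and $\rho_n=\Ad e_n$ for $n\in L$. The dual automorphism $\chi$ given by $\chi(e_n)=\bar z_ne_n$ commutes with $\rho$.

The action $\alpha^1\ot\rho$ with frame $V^1_n\ot e_n$ has the same datum as $\alpha^1$. So Theorem \ref{thm:Masuda} gives a cocycle conjugacy $\Xi$ from $\alpha^1$ to $\alpha^1\ot\rho$ with trivial module. Then $\Xi^{-1}(\id\ot\chi,1)\Xi$ is a self-conjugacy of $\alpha^1$ with trivial module and defect $\bar z$. Composing with it, we may assume that $z=1$.

For $a\in\ker\pi$ we have $V^i_a=1$, so $w_a=1$. The scalar $\bar\zeta$ cancels from the two sides of \eqref{eq:conj}. Evaluating that equation at $(k,a)$ gives $w_{ka}=w_k$. So $(\phi,w)$ descends to an element of $\cP_x$.
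\end{proof}

\begin{lemma}\label{lem:dense}
Every orbit of $\cU(P^2_x)$ in $\cP_x$ is dense.
\end{lemma}

\begin{proof}
Two elements of $\cP_x$ differ by a self-conjugacy $(\phi,w)$ of $(\alpha,u)=(\alpha^2,u^2)$ with $\md(\phi)=\id$ and $\wt\phi(V_n)=w_nV_n$. It suffices to approximate this self-conjugacy by pairs $(\Ad b,(b\alpha_g(b^*))_g)$.

By (F3), $\phi=\lim\Ad b_k$ for some unitaries $b_k\in P=P^2_x$. They define a unitary $W\in P^\fu$ with $WaW^*=\phi(a)$ for $a\in P$. Put $X_g=W^*w_g\alpha_g(W)$. By \eqref{eq:conj}, $\Ad(b_k^*w_g\alpha_g(b_k))\to\id$, so $X_g\in P_\fu$. The maps $\alpha_g$ induce a genuine action on $P_\fu$. Since $P_\fu$ commutes with $P$,
\begin{align*}
X_g\alpha_g(X_h)&=W^*w_g\alpha_g(w_h)u(g,h)\alpha_{gh}(W)u(g,h)^*\\
&=u(g,h)X_{gh}u(g,h)^*=X_{gh}.
\end{align*}
For $n\in\Lambda$, continuity of the canonical extension gives
\[
b_k^*w_n\alpha_n(b_k)=b_k^*\wt\phi(V_n)b_kV_n^*\to1
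\]
$*$-strongly, so $X_n=1$. Thus $X$ is a $1$-cocycle for $\Gamma/\Lambda$. By (F3) and (F4), $X_g=Z\alpha_g(Z^*)$ for some unitary $Z\in P_\fu$. Then $w_g=WZ\alpha_g(WZ)^*$, and a sequence of unitaries representing $WZ$ gives the required approximation along $\fu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
We define an auxiliary groupoid $\cE$. Its objects are the isomorphisms $\phi\colon P^1_x\to P^2_x$ with module $f_x$, for $x\in X$. For $g\in\cG$, an object $\phi$ over $s(g)$, and $w\in\cU(P^2_{t(g)})$, there is an arrow $(g,w)$ from $\phi$ to $\Ad w\circ\alpha^2_g\phi(\alpha^1_g)^{-1}$. If $(g,w)$ ends at $\phi_0$, the product is
\[
(g,w)(h,w')=\big(gh,\ \phi_0(u^1(g,h))^*\,w\,\alpha^2_g(w')\,u^2(g,h)\big).
\]
The two bracketings of $(g,w)(h,w')(k,w'')$ have second components
\[
\phi_0(U^1)^*\,w\,\alpha^2_g(w')\,\alpha^2_g\alpha^2_h(w'')\,U^2,
\]
with $U^i=u^i(g,h)u^i(gh,k)$ for one and $U^i=\alpha^i_g(u^i(h,k))u^i(g,hk)$ for the other. They agree because both actions have the same $\omega$. The arrows $(x,1)$ are identities. Every arrow has a left inverse, since $(h^{-1},1)(h,w')$ is of the form $(x,b)$ and $(x,b^*)(x,b)=(x,1)$. So $\cE$ is a groupoid. By \eqref{eq:conj}, a cocycle conjugacy with module $f$ is the same as a measurable morphism $\cG\to\cE$ that is a section of the projection $\cE\to\cG$.

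For $n\in\Lambda_x$, the unitary $\wt\phi(V^1_n)V_n^{2*}$ is $\theta$-invariant. It defines a loop $j_\phi(n)=(n,\wt\phi(V^1_n)V_n^{2*})$ at $\phi$. Condition \eqref{eq:framed} says that the section over $\Gamma_x$ agrees with $j_\phi$ on $\Lambda_x$. Let $(g,w)$ be an arrow from $\phi$ to $\phi'$, and let $n'={}^gn$. Using \eqref{eq:frame} and $f(\lambda^1)=\lambda^2$, we find that $(g,w)j_\phi(n)$ and $j_{\phi'}(n')(g,w)$ are both equal to
\[
\big(gn,\ \phi'(u^1(n',g))^*\,\wt\phi'(V^1_{n'})\,w\,V^{2*}_{n'}\,u^2(n',g)\big).
\]
Hence conjugation by the arrows $(g,w)$ is a homeomorphism $\cP_{s(g)}\to\cP_{t(g)}$. When $g$ is a unit, it is the action of $w$ defined above.

Take $T$ and $g_x$ as in Section \ref{sec:prelim}. Let $\gamma_x\colon\cP_x\to\cP_{Tx}$ be conjugation by $(g_x,1)$. Since $(g_x,1)(x,b)=(Tx,\alpha^2_{g_x}(b))(g_x,1)$, we have $\gamma_x(b\cdot\pi)=\alpha^2_{g_x}(b)\cdot\gamma_x(\pi)$. The graph of $T$ is a treeing, so the pairs $(\alpha^2_{g_x},\gamma_x)$ generate an action of $\cR$ by conjugacies of the field $\cU(P^2_x)\curvearrowright\cP_x$.

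By Lemmas \ref{lem:nonempty} and \ref{lem:dense}, Theorem \ref{thm:PSV} applies. It gives $\pi_x\in\cP_x$ and unitaries $b_x$ with $\pi_{Tx}=b_x\cdot\gamma_x(\pi_x)$. In other words, the arrow $(g_x,b_x)$ conjugates $\pi_x$ to $\pi_{Tx}$. By the normal form of the elements of $\cG$, the sections $\pi_x$ and the assignment $g_x\mapsto(g_x,b_x)$ extend to a measurable morphism $\cG\to\cE$. This is the required section.
\end{proof}

\section{Model actions}\label{sec:models}

For amenable groups and groupoids, model actions were constructed in \cite{Jo79,ST85,KT,Ma22}. We need a model that also exists for nonamenable groupoids, and that then has few central sequences.

\begin{theorem}\label{thm:model}
Let $\fa=(F,\Lambda,\mu,\lambda)$ be an $\omega$-datum on an ergodic groupoid $\cG$, with amenable groups $\Lambda_x$. If $\fa$ is of type $\mathrm{I}$, assume that $\cG$ is amenable. Then $\fa$ is the datum of an $\omega$-action on a field of injective factors.
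\end{theorem}

\begin{proof}
The type is constant by ergodicity. We first suppose that it is not I.

\textit{Step 1: normalization.} In types $\mathrm{II}_\infty$ and III, let $(S,\varphi)=(R,\tau)\ot(R_\infty,\psi_0)$, where $\psi_0$ is any faithful normal state. In type $\mathrm{II}_1$, let $(S,\varphi)=(R,\tau)$. In the latter case, every cocycle of the translation flow is a coboundary, so we may assume that $\lambda((x,r),n)=1$. Then \eqref{eq:c2} and \eqref{eq:c3} show that $\mu$ and $\lambda$ are scalar and do not depend on the real variable. In that case we replace $F_x$ by $\C$ in the construction.

\textit{Step 2: an $\omega$-action.} Take $\cK$, $A_x$ and $c$ from the proof of Lemma \ref{lem:resolution}. Let $\rho$ be the Bernoulli action of $\cK$ on the factors $S_x=\bigotimes_{k\in\cK^x}(S,\varphi)$. A nontrivial isotropy element $k$ moves a central sequence of trace zero unitaries in one copy of $R$ into another tensor leg. So $\rho_k$ is centrally nontrivial, and $\wt\rho_k$ is outer.

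Put $Q_x=S_x\rtimes A_x$, with canonical unitaries $e_a$. For $\xi\in\T^{\cG^x}$ whose class $\dot\xi$ lies in $A_x$, put $e_\xi=\xi(x)e_{\dot\xi}$. This is multiplicative in $\xi$, and sends constant functions to the corresponding scalars. Define
\[
\gamma_g(se_\xi)=\rho_{(1,g)}(s)\,e_{g\xi},\qquad u(g,h)=e_{c(g,h)}.
\]
By the product rule of $\cK$ and \eqref{eq:res}, $(\gamma,u)$ is an $\omega$-action on $(Q_x)$. Let $d(g,n)$ be the associated unitaries.

\textit{Step 3: inserting the datum.} By \eqref{eq:c1}, $(\gamma\ot\id,u\ot\mu)$ is a cocycle action of $\Lambda_x$ on $Q_x\ot F_x$. Let $T_x$ be its crossed product, with canonical unitaries $V_n$. For $g\in\cG\times\R$, define $\delta_g\colon T_{s(g)}\to T_{t(g)}$ by
\[
\delta_g(q\ot z)=\gamma_g(q)\ot g\cdot z,\qquad\delta_g(V_n)=\lambda(g,n)\,d(g,n)\,V_{{}^gn}.
\]
By \eqref{eq:d1} and \eqref{eq:c2}, these formulas respect the crossed product relations. They are compatible with the expectations onto $Q_x\ot F_x$, so they define an isomorphism. By \eqref{eq:d2} and \eqref{eq:c3}, $(\delta,u)$ is an $\omega$-action of $\cG\times\R$. By \eqref{eq:c4}, $\delta_n=\Ad V_n$ for $n\in\Lambda_x$.

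Put $L_x=\pi^{-1}(\Lambda_x)$ and $V_{(a,n)}=e_aV_n$. Then $T_x$ is the crossed product of $S_x\ot F_x$ by the amenable group $L_x$, acting through $\rho\ot\id$ with a $\cU(F_x)$-valued $2$-cocycle. In particular, $T_x$ is injective.

In type $\mathrm{II}_1$, put $\cT_x=T_x$. Otherwise put $\cT_x=\wt T_x=(\wt S_x\ot F_x)\rtimes L_x$, where $\wt S_x$ is a $\mathrm{II}_\infty$ factor because $S_x$ is of type $\mathrm{III}_1$. We keep the notation $\delta_g$ for the canonical extension to $\cT_x$. Suppose that $g\in\Gamma_x$, and that $W\in\cT_x$ satisfies $Ws=\rho_{(1,g)}(s)W$ for all $s\in S_x$. By slicing and (F2), the Fourier coefficient of $W$ at $l\in L_x$ vanishes unless $l=(1,g)$. It follows that $\cZ(\cT_x)=F_x$, and that $\delta_g$ is inner on $\cT_x$ exactly when $g\in\Lambda_x$. In type $\mathrm{II}_1$ we are done, with $P_x=T_x$ and $\alpha=\delta$.

\textit{Step 4: the infinite types.} Let $\theta^0$ be the dual flow on $\cT_x=\wt T_x$, which is trivial on $F_x$. Put
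\[
\theta_r=\theta^0_r\,\delta_{(x,r)},\qquad P_x=\cT_x^\theta.
\]
The flow $\theta$ scales the canonical trace by $e^{-r}$ and restricts to the given flow on $F_x$. The maps $\delta_g$, $g\in\cG$, preserve the trace and commute with $\theta$, and $u$ is $\theta$-invariant. By (F1), $\cT_x$ is the core of $P_x$, and $\delta$ is the canonical extension of an $\omega$-action $(\alpha,u)$ on $(P_x)$.

So $P_x$ is an injective factor with flow $F_x$. If this is the translation flow, then $P_x$ is of type $\mathrm{II}_\infty$, because its core is. Otherwise it is of type III. The unitaries $V_n$ form a frame, and \eqref{eq:frame} holds with the given $\mu$ and $\lambda$.

\textit{Step 5: type I.} First realize the same datum with its type changed to $\mathrm{II}_1$. All isotropy elements then act by inner automorphisms. The isomorphisms $\alpha_{g_x}$ generate an action of $\cR$. By Theorem \ref{thm:unique}, it is cocycle conjugate to the trivial action on the constant field $R$. So we may assume that $P_x=R$ and that all $\alpha_g$ are inner. After a perturbation, $\alpha_g=\id$ and $u$ is scalar. The pair $(\id,u)$ on the required type I factor has datum $\fa$.
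\end{proof}

\section{Classification of regular subalgebras}\label{sec:class}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $M$ be as in the statement, and choose a system for it by Proposition \ref{prop:structure}(2). Its action on $B$ agrees with $\alpha$ modulo inner automorphisms. After a perturbation and a twist, it is therefore equal to $(\alpha,u)$. By Proposition \ref{prop:structure}(4), the extensions under consideration correspond to cocycle conjugacy classes of $\bar\omega$-actions $(\beta,v)$ of $\cG$. By \eqref{eq:MH} and Lemma \ref{lem:amenable}, the actions that occur are those for which $Y$ is ergodic and amenable and the factors $C_y$ are injective. Theorem \ref{thm:unique}, applied to $\cH$, shows that they are classified by $(Y,\fb)$. Theorem \ref{thm:model} shows that every such pair occurs.
\end{proof}

\begin{remark}\label{rem:universal}
Let $G\subset\Out(R)$ be any countable subgroup. Take $Y=G$, and let $\fb$ be the datum of type III with $F_y=\C$. Then $G\ltimes Y$ is the transitive equivalence relation, so $M\cong R\ot R_\infty\ot\mathcal B(\ell^2G)\cong R_\infty$. By Theorem \ref{thm:B}, two subfactors of $R_\infty$ obtained in this way are conjugate if and only if the subgroups are conjugate in $\Out(R)$. By \cite[Theorem B]{BV}, every nonamenable $G$ thus gives uncountably many nonconjugate regular subfactors with the same invariant.

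The proof of Theorem \ref{thm:B} also applies when $B$ is not injective. It then classifies the regular extensions for which $C$ is injective and $\cH$ is ergodic and amenable.
\end{remark}

\begin{proof}[Proof of (ii)$\Rightarrow$(i) in Theorem \ref{thm:A}]
Take two systems with isomorphic invariants. After the identifications and a twist, they have the same $\cG$, $\omega$ and $Y$, and $\fa_1\cong\fa_2$, $\fb_1\cong\fb_2$. Since $\cH$ is amenable, the actions $\beta^i$ are cocycle conjugate by Theorem \ref{thm:unique}. If $\cG$ is amenable, so are the actions $\alpha^i$, and Proposition \ref{prop:structure}(3) applies.

Suppose that $B$ is of type I. By freeness, $\cG$ has trivial isotropy, and hence so does $\cH$. We may assume that both fields are constant and equal, that $\alpha^i_g=\id$, and that $u^i$ is scalar. Twist the first system by the $2$-cocycle $u^2/u^1$. The actions on $B$ become equal, and $\omega$ is unchanged. The datum $\fb_1$ is also unchanged, because $\cH$ has trivial isotropy. We conclude as before.
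\end{proof}

We now describe the flow of weights of $M$. Let $\fI=(\cG,\omega,Y,\fa,\fb)$, with $\fa=(F,\Lambda,\mu,\lambda)$ and $\fb=(F',\Lambda',\mu',\lambda')$. We omit $p$ from the arguments of $\mu$ and $\lambda$. On the group $\Sigma_y=\{n\in\Lambda'_y:p(n)\in\Lambda_{p(y)}\}$, the cochain $\mu\ot\mu'$ is a $2$-cocycle. Let $\cD_y$ be the twisted group von Neumann algebra with central coefficients $F_{p(y)}\ot F'_y$ and unitaries $W_n$, $n\in\Sigma_y$, satisfying
\[
W_mW_n=(\mu(m,n)\ot\mu'(m,n))^*\,W_{mn}.
\]
Let $\eta_{(h,r,r')}$, for $(h,r,r')\in\cH\times\R^2$, act on the coefficients by $(p(h),r)\ot(h,r')$, and on the unitaries by
\[
W_n\mapsto\big(\lambda((h,r),n)\ot\lambda'((h,r'),n)\big)^*\,W_{{}^hn}.
\]
This is an action by \eqref{eq:c2} and \eqref{eq:c3}. Let $\nu$ be the measure on $Y$. If $h$ belongs to a full bisection inducing the transformation $S$ of $Y$, put $\Delta(h)=-\log\frac{dS_*\nu}{d\nu}(t(h))$.

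\begin{definition}\label{def:flow}
We denote by $F(\fI)$ the algebra of elements of $\int_Y^\oplus\cD_y$ that are invariant under all $\eta_{(h,\Delta(h)+r,-r)}$, with $h\in\cH$ and $r\in\R$. Its flow is given by $\eta_{(y,r,0)}$.
\end{definition}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Condition (a) is necessary by \eqref{eq:MH} and Lemma \ref{lem:amenable}, and (b) is necessary because $\alpha$ is free. In type I we can arrange $\alpha_g=\id$, and then $\omega=\partial u$. This gives (c).

Conversely, assume (a), (b) and (c). Theorem \ref{thm:model} realizes $\fb$. It also realizes $\fa$ when the type is not I, since the groups $\Lambda_x$ are abelian. If $\fa$ is free and of type I, then $\Gamma_x=\Lambda_x$ is trivial, and $\fa$ is realized by $(\id,u)$ for any scalar $u$ with $\partial u=\omega$. The resulting system gives an injective factor, by \eqref{eq:MH} and Lemma \ref{lem:amenable}.

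The datum of the pullback of $\alpha$ to $\cH$ is determined by $\fa$. As $\cH$ is amenable, Theorem \ref{thm:unique} determines both actions in \eqref{eq:MH} up to cocycle conjugacy. So $\fI$ determines $M$, even when $\cG$ is not amenable.

It remains to compute the flow. The core of $B_{p(y)}\ot C_y$ is the fixed point algebra of $\theta_r\ot\theta_{-r}$ in $\widehat N_y=\wt B_{p(y)}\ot\wt C_y$, through the identification $(\varphi\ot\psi)^{is}=\varphi^{is}\ot\psi^{is}$. Use $\nu$ to write $\wt N$ as the direct integral of these cores. The canonical extension of $\Ad\ell(\cV)|_N$ is then given on the fibers by
\[
\theta_{\Delta(h)}\wt\alpha_{p(h)}\ot\wt\beta_h\qquad(h\in\cV).
\]
Let $\widehat M$ be the crossed product of $(\widehat N_y)$ by $\cH$, for these maps and the cocycle $u\ot v$. The action $\theta_r\ot\theta_{r'}$ of $\R^2$ extends to $\widehat M$, fixing all $\ell(\cV)$. The core $\wt M=\wt N\rtimes\cH$ is the fixed point algebra of the antidiagonal subgroup, and its dual flow is given by $(r,0)$.

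An element of $N'\cap\widehat M$ has its Fourier coefficients supported on the isotropy bundle, where $\Delta=0$. By slicing and (F2), they are supported on $\Sigma$. Let $V$ and $V'$ be frames for the two actions, and let $\ell_n$ be the canonical unitaries of the isotropy groups. The unitaries $W_n=(V_{p(n)}\ot V'_n)^*\ell_n$ commute with $\widehat N_y$. By \eqref{eq:frame}, they satisfy the relations of $\cD_y$. Using (F2) again, we get $N'\cap\widehat M=\int^\oplus\cD_y$.

By \eqref{eq:frame}, $\Ad\ell(\cV)$ acts on this algebra by $\eta_{(h,\Delta(h),0)}$, and $\R^2$ acts by $\eta_{(y,r,r')}$. Therefore $\cZ(\wt M)=M'\cap\wt M=F(\fI)$.
\end{proof}

\section{Sharpness of the hypotheses}\label{sec:sharp}

\subsection{Nonamenable groupoids}
Call an inclusion $B\subset M$ \emph{McDuff} if there are unitaries $a_k,b_k\in B$ with $a_kb_k=-b_ka_k$ that form centralizing sequences in $M$. Every inclusion of the form $B\ot R\subset M\ot R$ is McDuff.

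\begin{proposition}\label{prop:mcduff}
Consider a system in which $(\alpha,u)$ is the action of Theorem \ref{thm:model} for a free datum that is not of type $\mathrm{I}$. If $B\subset M$ is McDuff, then $\cG$ is amenable.
\end{proposition}

\begin{proof}
We keep the notation of Section \ref{sec:models}, and put $(\cT,\tau)=\int^\oplus(\cT_x,\tau_x)$. So $\cT$ is $B$ in type $\mathrm{II}_1$ and $\wt B$ otherwise. Let $D_x\subset\cT_x$ be $\C$ in the first case. In the second case, let it be the core $F_x\ot L(\R)$ of $F_x$, embedded using the canonical expectation $T_x\to F_x$. The algebra $D=\int^\oplus D_x$ is abelian, and $\tau$ is semifinite on it. Let $E_D$ be the trace preserving expectation, and $e_D$ the corresponding projection on $L^2(\cT)$.

Let $\cT^0_x$ be generated by $D_x$ and the $V_l$, $l\in L_x$. For a finite set $J\subset\cK^x$, let $H_J$ be the closed span of the vectors $(\prod_{k\in J}s_k)\xi$. Here $\xi\in L^2(\cT^0_x)$, and $s_k$ belongs to the $k$-th leg of $S_x$ with $\varphi(s_k)=0$. The trace preserving expectation onto $\cT^0_x$ restricts to the product state on $S_x$. Hence
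\[
L^2(\cT_x)=\bigoplus_JH_J,
\]
and each $H_J$ is a right $D_x$-module. The trace preserving map $\delta_g$ sends $D_{s(g)}$ onto $D_{t(g)}$ and $H_J$ onto $H_{(1,g)J}$.

For $f\in L^\infty(\cG)$, let $\Pi(f)$ be the decomposable operator on $L^2(\cT)$ that vanishes on $H_\emptyset$ and acts on $H_J$, $J\neq\emptyset$, by the scalar $|J|^{-1}\sum_{k\in J}f(\pi(k))$. For $a\in\cT$, put
\[
h_a(f)=e_D\,a^*\,\Pi(f)\,a\,e_D .
\]
This operator on $L^2(D)$ commutes with $D$, so it is an element of $D$. The map $h_a$ is positive and $L^\infty(X)$-linear. For a full bisection $\cV$, let $\delta_\cV$ be the automorphism of $\cT$ given on the fibers by $\delta_g$, $g\in\cV$. Then
\[
\delta_\cV(h_a(f))=h_{\delta_\cV(a)}(\cV\cdot f).
\]

Let $a_k,b_k$ be as in the definition of a McDuff inclusion. Define $h=\lim_{\fu}(h_{a_k}+h_{b_k})$, pointwise in the weak topology. On $B$ we have $\delta_\cV=\Ad\ell(\cV)$. So $\delta_\cV(a_k)-a_k\to0$ strongly, and likewise for $b_k$. It follows that $h\colon L^\infty(\cG)\to D$ is equivariant.

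We claim that $h(1)\geq\frac12$. Let $s\in\cT$ be given in each fiber by a fixed Haar unitary of the copy of $R$ in the leg indexed by the unit $x$. It commutes with $D$. The space $H'=H_\emptyset\ominus L^2(D_x)$ is spanned by vectors $V_l\xi$, with $l$ nontrivial and $\xi\in L^2(D_x)$. For $j\ne0$,
\[
s^jV_l\xi s^{-j}=s^j\rho_l(s^{-j})V_l\xi\in H_{\{x,l\}}.
\]
So the subspaces $s^jH's^{-j}$, $j\in\Z$, are pairwise orthogonal.

Let $q\in D$ be a projection of finite trace. The sequence $a_k$ is centralizing in $B$, hence in $\cT$ by continuity of the canonical extension. So $\|s(a_kq)s^*-a_kq\|_2\to0$. By the orthogonality just noted, the projection of $a_kq$ onto $\int^\oplus H'$ tends to zero. The same holds for $b_k$. Writing $a_k'=E_D(a_k)$ and $b_k'=E_D(b_k)$, we get
\[
\tau(h(1)q)=\lim_{\fu}\big(\|(a_k-a_k')q\|_2^2+\|(b_k-b_k')q\|_2^2\big).
\]
Since $a_k'$, $b_k'$ and $q$ commute,
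\[
2\|q\|_2=\|(a_kb_k-b_ka_k)q\|_2\le2\|(a_k-a_k')q\|_2+2\|(b_k-b_k')q\|_2 .
\]
Thus $\tau(h(1)q)\ge\tau(q)/2$, which proves the claim.

In type $\mathrm{II}_1$ we have $D=L^\infty(X)$, and we put $\Phi=\id$. Otherwise, the commuting flows $\theta^0_r$ and $\delta_{(x,r)}$ give an action of $\R^2$ on $D$. It commutes with all $\delta_\cV$, and its fixed point algebra is $L^\infty(X)$. Averaging with an invariant mean on $\R^2$ gives an equivariant conditional expectation $\Phi\colon D\to L^\infty(X)$. In both cases, $f\mapsto\Phi(h(f))/\Phi(h(1))$ is an equivariant conditional expectation $L^\infty(\cG)\to L^\infty(X)$. So $\cG$ is amenable.
\end{proof}

\begin{proof}[Proof of (i)$\Rightarrow$(ii) in Theorem \ref{thm:A}]
Suppose that $\cG$ is not amenable and $B$ is not of type I. In a system for $B\subset M$, replace $\alpha$ by the model action $\alpha^0$ with the same datum. This gives an inclusion $B^0\subset M^0$. Using $\alpha^0\ot\id_R$ instead gives $B^0\ot R\subset M^0\ot R$. Both inclusions have the same invariant as $B\subset M$. By Theorem \ref{thm:C}, both ambient factors are isomorphic to $M$. The second inclusion is McDuff, and by Proposition \ref{prop:mcduff} the first is not. So one of them is not isomorphic to $B\subset M$.
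\end{proof}

\subsection{Subalgebras without expectation}
The Weyl group of an irreducible subfactor $B\subset M$ is $\cN_M(B)/\cU(B)$.

\begin{proof}[Proof of Theorem \ref{thm:D}]
Let $\gamma$ be an outer automorphism of $R$ with $\gamma^2=\id$. Let $R_1=R\rtimes_\gamma\Z/2\Z$, with canonical unitary $e$ and trace $\tau$. For $\varepsilon\in[0,1)$, put $\varphi_\varepsilon=\tau((1+\varepsilon e)\,\cdot\,)$ and
\[
(M,\varphi)=(R_\infty,\psi_0)\ot\bigotimes_{j\ge1}(R_1,\varphi_\varepsilon)\cong R_\infty .
\]
Let $B=B_\varepsilon$ be generated by $R_\infty$ and the copies of $R$. Since $\varphi_\varepsilon|_R=\tau$, we have $B=R_\infty\ot\bigotimes_j(R,\tau)\cong R_\infty$.

For $g\in G=\bigoplus_j\Z/2\Z$, put $e_g=\bigotimes_je^{g_j}$. These unitaries normalize $B$ and generate $M$ together with $B$. They act on $B$ by $\id\ot\bigotimes_j\gamma^{g_j}$. This action does not depend on $\varepsilon$, and it is centrally free because its canonical extension is outer.

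Let $M_n$ and $B_n$ be the parts of $M$ and $B$ formed by $R_\infty$ and the first $n$ legs. Let $E_n\colon M\to M_n$ be the slice map. Then $E_n(a)\to a$ strongly for $a\in M$, and $\psi E_n\to\psi$ in norm for $\psi\in M_*$. If $a\in B'\cap M$, then $E_n(a)\in B_n'\cap M_n=\C$. So $B$ is irreducible.

Let $\hat\gamma_j\in\Aut(M)$ be the dual automorphism on the $j$-th leg. It fixes $B$ pointwise and satisfies $\varphi\hat\gamma_j\le c\varphi$, where $c=\frac{1+\varepsilon}{1-\varepsilon}$. For $j>n$, this gives
\[
\|\hat\gamma_j(a)-a\|_\varphi\le(1+\sqrt c)\,\|a-E_n(a)\|_\varphi .
\]
So $\hat\gamma_j(a)\to a$ strongly. Let $w\in\cN_M(B)$. Then $w^*\hat\gamma_j(w)\in B'\cap M=\C$, so $\hat\gamma_j(w)=\pm w$, and the sign is $+$ for all large $j$. Hence, for some $g\in G$, the unitary $we_g^*$ is fixed by every $\hat\gamma_j$. Then $E_n(we_g^*)\in B_n$ for all $n$, so $we_g^*\in B$. The Weyl group is therefore exactly $G$.

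For a normal state $\psi$ on $M$, put
\[
I(\psi)=\limsup_{g\to\infty}\ \sup\{|\psi(be_g)|:b\in B,\ \|b\|\le1\}.
\]
We have $\varphi_\varepsilon(be)=\varepsilon\tau(b)$ for $b\in R$. If $\psi=\psi E_n$, the functional $b\mapsto\psi(be_g)$ on $B$ is thus the tensor product of a functional of norm at most $1$ on $B_n$ and $\varepsilon^m\tau$, where $m$ is the number of indices $j>n$ with $g_j\neq0$. For all but finitely many $g$ we have $m\geq1$, so its norm is at most $\varepsilon$. Equality holds when $g$ is supported at a single index $j>n$. So $I(\psi)=\varepsilon$. Since $I$ is norm continuous, $I(\psi)=\varepsilon$ for every normal state $\psi$.

An isomorphism of inclusions maps the cosets $\cU(B)e_g$ bijectively to the corresponding cosets, so it preserves $I$. Hence $\varepsilon$ is a conjugacy invariant.

For $\varepsilon=0$, there is a $\varphi$-preserving expectation onto $B$. Conversely, a normal expectation $E\colon M\to B$ satisfies $E(e_g)=0$ for $g\neq0$, by outerness. Then $I(\varphi E)=0$, so $\varepsilon=0$.
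\end{proof}

\begin{thebibliography}{KwST}

\bibitem[AR]{AR} C. Anantharaman-Delaroche and J. Renault, \emph{Amenable groupoids}, Monogr. Enseign. Math. 36, Geneva, 2000.

\bibitem[BGGP]{BGGP} K. C. Bakshi, V. P. Gupta, Guruprasad and B. Pal, \emph{Regular diagonal subfactors}, arXiv:2607.13822.

\bibitem[BV]{BV} A. Brothier and S. Vaes, \emph{Families of hyperfinite subfactors with the same standard invariant and prescribed fundamental group}, J. Noncommut. Geom. 9 (2015); arXiv:1309.5354.

\bibitem[Cam]{Cam} J. M. Cameron, \emph{Structure results for normalizers of $\mathrm{II}_1$ factors}, Internat. J. Math. 22 (2011), no.~7.

\bibitem[Ch]{Ch} S. Chakraborty, \emph{Classification of regular subalgebras of injective type III factors}, arXiv:2304.12243.

\bibitem[Cho]{Cho} M. Choda, \emph{A characterization of crossed products of factors by discrete outer automorphism groups}, J. Math. Soc. Japan 31 (1979), no.~2.

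\bibitem[Co75]{Co75} A. Connes, \emph{Outer conjugacy classes of automorphisms of factors}, Ann. Sci. \'Ecole Norm. Sup. 8 (1975), 383--419.

\bibitem[Co76]{Co76} A. Connes, \emph{Classification of injective factors}, Ann. of Math. 104 (1976), 73--115.

\bibitem[CFW]{CFW} A. Connes, J. Feldman and B. Weiss, \emph{An amenable equivalence relation is generated by a single transformation}, Ergodic Theory Dynam. Systems 1 (1981), 431--450.

\bibitem[CT]{CT} A. Connes and M. Takesaki, \emph{The flow of weights on factors of type III}, Tohoku Math. J. 29 (1977), 473--575.

\bibitem[Ha]{Ha} U. Haagerup, \emph{Connes' bicentralizer problem and uniqueness of the injective factor of type $\mathrm{III}_1$}, Acta Math. 158 (1987), 95--148.

\bibitem[Jo79]{Jo79} V. F. R. Jones, \emph{An invariant for group actions}, in Alg\`ebres d'op\'erateurs, Lecture Notes in Math. 725, Springer, 1979.

\bibitem[Jo83]{Jo83} V. F. R. Jones, \emph{A converse to Ocneanu's theorem}, J. Operator Theory 10 (1983), 61--63.

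\bibitem[JT]{JT} V. F. R. Jones and M. Takesaki, \emph{Actions of compact abelian groups on semifinite injective factors}, Acta Math. 153 (1984), 213--258.

\bibitem[KaST]{KaST} Y. Katayama, C. E. Sutherland and M. Takesaki, \emph{The characteristic square of a factor and the cocycle conjugacy of discrete group actions on factors}, Invent. Math. 132 (1998), 331--380.

\bibitem[KT]{KT} Y. Katayama and M. Takesaki, \emph{Outer actions of a countable discrete amenable group on approximately finite dimensional factors I, General theory}, arXiv:math/0301375.

\bibitem[KwST]{KwST} Y. Kawahigashi, C. E. Sutherland and M. Takesaki, \emph{The structure of the automorphism group of an injective factor and the cocycle conjugacy of discrete abelian group actions}, Acta Math. 169 (1992), 105--130.

\bibitem[Kr]{Kr} W. Krieger, \emph{On ergodic flows and the isomorphism of factors}, Math. Ann. 223 (1976), 19--70.

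\bibitem[Ma13]{Ma13} T. Masuda, \emph{Unified approach to the classification of actions of discrete amenable groups on injective factors}, J. Reine Angew. Math. 683 (2013), 1--47.

\bibitem[Ma22]{Ma22} T. Masuda, \emph{Classification of outer actions of discrete amenable groupoids on injective factors}, J. Math. Soc. Japan 74 (2022), 873--901.

\bibitem[Oc]{Oc} A. Ocneanu, \emph{Actions of discrete amenable groups on von Neumann algebras}, Lecture Notes in Math. 1138, Springer, 1985.

\bibitem[PSV]{PSV} S. Popa, D. Shlyakhtenko and S. Vaes, \emph{Classification of regular subalgebras of the hyperfinite $\mathrm{II}_1$ factor}, J. Math. Pures Appl. 140 (2020), 280--308.

\bibitem[ST85]{ST85} C. E. Sutherland and M. Takesaki, \emph{Actions of discrete amenable groups and groupoids on von Neumann algebras}, Publ. Res. Inst. Math. Sci. 21 (1985), 1087--1120.

\bibitem[ST98]{ST98} C. E. Sutherland and M. Takesaki, \emph{Right inverse of the module of approximately finite-dimensional factors of type III and approximately finite ergodic principal measured groupoids}, Fields Inst. Commun. 20 (1998), 149--159.

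\bibitem[Ta]{Ta} M. Takesaki, \emph{Theory of operator algebras II}, Springer, 2003.

\end{thebibliography}

\end{document}
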